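\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf{1}}

\title{Global well-posedness and scattering for the $k$-generalized KP-I equations in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the Kadomtsev--Petviashvili I (KP-I) equations on $\R^2$ with nonlinearity $\pm\partial_x(|u|^ku)$. For $2\le k<4$ we prove local well-posedness in the energy space for data of any size, with a Lipschitz flow. Hence the defocusing equations, including the modified KP-I equation, are globally well-posed in that space. For $2<k<4$ we also prove that all these global solutions scatter. The proofs combine smoothing and maximal function estimates in both space directions with a positive commutator argument and a frequency-truncated interaction Morawetz estimate.
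\end{abstract}

\section{Introduction}

This paper concerns the initial value problem (IVP) for the $k$-generalized KP-I equations
\begin{equation}\label{KP}
\left\{\begin{array}{l}
u_t+u_{xxx}-\partial_x^{-1}u_{yy}=\mu\,\partial_x(|u|^ku),\quad (t,x,y)\in\R\times\R^2,\\
u(0,x,y)=u_0(x,y),
\end{array}\right.
\end{equation}
where $u$ is real-valued, $k\in[2,4)$ is a real number and $\mu\in\{\pm1\}$. The case $\mu=1$ is called defocusing. We write $(\xi,\eta)$ for the Fourier variables and set
\[
\Theta=\partial_x^{-1}\partial_y,\qquad \theta=\eta/\xi,\qquad D=|\partial_x|,\qquad f(u)=\mu|u|^ku .
\]

With a quadratic nonlinearity, \eqref{KP} is the classical model for long waves with weak transverse effects and strong surface tension. For $k=2$ it is the modified KP-I equation, which arises for sound waves in antiferromagnets \cite{TF}. Formally, solutions conserve the mass and the energy
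\[
M(u)=\int u^2,\qquad E(u)=\frac12\int \big(u_x^2+(\Theta u)^2\big)+\frac{\mu}{k+2}\int|u|^{k+2}.
\]
The energy space is therefore
\[
Y=\{\phi\in L^2(\R^2):\ \|\phi\|_Y:=\|\phi\|_2+\|\phi_x\|_2+\|\Theta\phi\|_2<\infty\}.
\]
The scaling $u\mapsto\lambda^{2/k}u(\lambda^3t,\lambda x,\lambda^2y)$ preserves $\|D^{s_k}u\|_2$, where $s_k=\frac32-\frac2k$. Thus our range is mass-supercritical and ends at the energy-critical power $k=4$.

For the quadratic equation, Molinet, Saut and Tzvetkov \cite{MST} showed that the flow is not of class $C^2$, and Ionescu, Kenig and Tataru \cite{IKT} proved global well-posedness in $Y$. Much less is known for higher powers. Smooth local solutions were constructed by Saut \cite{Sa} and by I\'orio and Nunes \cite{IN}. Kenig and Ziesler \cite{KZ1,KZ2} treated $k=2$ by means of smoothing and maximal function estimates, at regularities above the energy level; see \cite{Bo} for periodic settings. Hayashi, Naumkin and Saut \cite{HNS} described the asymptotics of small solutions in weighted spaces. The focusing equations have solitary waves \cite{dBS}. A low regularity local theory is available for the generalized KP-II equations \cite{Gr}, whose energy is not coercive. To the best of our knowledge, for $k\ge2$ the well-posedness of \eqref{KP} in $Y$ was open, and so were global well-posedness and scattering for large data in the defocusing case. For one-dimensional counterparts of the last question, see \cite{FLPV,CLS2}.

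Our purpose is to answer these questions. The starting point is the scheme used by Campos, Linares and Santos \cite{CLS} for the dispersion generalized Benjamin--Ono equations, which descends from Kenig, Ponce and Vega \cite{KPV}. One works in norms where a space variable is integrated last. Half a derivative is gained on the solution and half on the forcing term, and the remaining factors go into a scattering norm without derivatives.

Let $U(t)$ be the Fourier multiplier with symbol $e^{it\omega}$, $\omega=\xi^3+\eta^2/\xi$, and let $\Gamma F(t)=\int_0^tU(t-s)F(s)\,ds$. On the time interval $[0,T]$, with $0<T\le\infty$, define
\[
\|F\|_{\N_T}=\inf_{F=H+D^{1/2}G}\Big(\|H\|_{L^{4/3}_{txy}}+\|G\|_{L^1_yL^2_{tx}}+\|G\|_{L^{8/7}_xL^{8/5}_{ty}}\Big),
\]
\[
\|z\|_{X_T}=\inf_{z=U(t)\phi+\Gamma F}\big(\|\phi\|_2+\|F\|_{\N_T}\big).
\]
The resolution space and the auxiliary space are given by
\[
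\|u\|_{X^1_T}=\|u\|_{X_T}+\|u_x\|_{X_T}+\|\Theta u\|_{X_T},\qquad
S_T=L^k_yL^\infty_{tx}\cap L^{4k/3}_xL^{4k}_{ty}\cap L^{4(k-1)}_{txy}.
\]
We will see that $X^1_T\subset C([0,T];Y)$. By a solution we mean a function $u\in X_T^1$ with $u=U(t)u_0+\Gamma\partial_xf(u)$. Our first result is the following.

\begin{theorem}[Local well-posedness]\label{T1}
Let $2\le k<4$ and $\mu=\pm1$. For every $B>0$ there is $T=T(B)>0$ such that, if $\|u_0\|_Y\le B$, then \eqref{KP} has a unique solution $u\in X^1_T$. The map $u_0\mapsto u$ is Lipschitz from this ball of $Y$ to $X_T^1$. Mass and energy are conserved.
\end{theorem}

\begin{theorem}[Global well-posedness]\label{T2}
Let $2\le k<4$ and $\mu=1$. For every $u_0\in Y$ the solution is global, and it is bounded in $Y$ uniformly in time.
\end{theorem}

For the focusing sign, put $\mathcal G(\phi)=\|\phi_x\|_2^2+\|\Theta\phi\|_2^2$ and let $c_k$ be the best constant in
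\begin{equation}\label{GN}
\int|\phi|^{k+2}\le c_k\,M(\phi)^{1-k/4}\,\mathcal G(\phi)^{3k/4}.
\end{equation}

\begin{corollary}[Focusing case]\label{C1}
Let $2\le k<4$, $\mu=-1$ and $0\ne u_0\in Y$. Let $g_0$ be the maximum point on $(0,\infty)$ of
$p(g)=\frac g2-\frac{c_k}{k+2}M(u_0)^{1-k/4}g^{3k/4}$. If $E(u_0)<p(g_0)$ and $\mathcal G(u_0)<g_0$, then the solution is global and bounded in $Y$.
\end{corollary}

We turn to the behavior for large times.

\begin{proposition}[Scattering criterion]\label{P1}
Let $2<k<4$ and $\mu=\pm1$. For every $B>0$ there is $\varepsilon>0$ with the following property. If $\|u_0\|_Y\le B$ and $\|U(t)u_0\|_{S_\infty}\le\varepsilon$, then the solution belongs to $X^1_\infty$ and $U(-t)u(t)$ converges in $Y$ as $t\to+\infty$. This applies, in particular, to all small data in $Y$.
\end{proposition}

\begin{theorem}[Scattering for large data]\label{T3}
Let $2<k<4$ and $\mu=1$. For every $u_0\in Y$ there are $u_\pm\in Y$ such that
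\[
\lim_{t\to\pm\infty}\|u(t)-U(t)u_\pm\|_Y=0 .
\]
\end{theorem}

\begin{remark}
The uniqueness class contains every solution in $C([0,T];H^2\cap Y)$, since then $\partial_xf(u)$, $\partial_x^2f(u)$ and $\partial_yf(u)$ lie in $L^{4/3}_{txy}$. The proofs of Theorem \ref{T1} and Proposition \ref{P1} also apply to $f(u)=\pm u^4$, with $k=3$ and the corresponding energy.
\end{remark}

\begin{remark}
For $k=2$ we do not prove scattering. We obtain only the averaged decay in Proposition \ref{decay}. The endpoint $k=4$ is not treated.
\end{remark}

The scheme of \cite{CLS} meets two obstacles here. First, the velocity in $x$ vanishes on the curves $|\theta|=\sqrt3|\xi|$. As in \cite{KZ2}, we use smoothing in $y$ near these curves, and we complement it with maximal function estimates that hold at the energy level. Second, the smoothing in $y$ gains exactly half a derivative, as in the Benjamin--Ono case left out of \cite{CLS}. One must then put $|u|^k$ in $L^1_yL^\infty_{tx}$, and this norm is not small on short time intervals. Following an idea of Vento \cite{Ve}, we move a frozen, smooth part of the coefficient into the linear operator. We invert that operator by a positive commutator argument in the spirit of Kato \cite{Ka}.

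For scattering, we turn the transverse virial identity of \cite{TF,Sa} into an interaction Morawetz estimate \cite{CKSTT}, localized in space as in \cite{DM}. Low frequencies in $x$ have to be removed from it. The passage from averaged decay to scattering follows \cite{Tao,ADM}.

Section \ref{S2} fixes the notation and proves the linear estimates. Section \ref{S3} contains the local and global theory, and Section \ref{S4} is devoted to scattering. By the symmetry $(t,x)\mapsto(-t,-x)$, we only consider $t\ge0$.

\section{Notations and Linear Estimates}\label{S2}

We write $\|\cdot\|_q$ for the norm of $L^q(\R^2)$. The letter $\delta$ stands for positive constants that depend only on $k$ and may change from line to line. Fix an even function $\psi\in C_c^\infty([-2,2])$, nonincreasing on $\R_+$ and equal to $1$ on $[-1,1]$. Put $\varphi(s)=\psi(s)-\psi(2s)$ and $\chi(s)=\one_{s>0}(1-\psi(2s))$.

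Let $\Pi_\pm$ be the multipliers with symbols $\chi(\pm\theta/|\xi|)$, and let $\Pi_0=1-\Pi_+-\Pi_-$. Thus $\pm\theta\ge|\xi|/2$ on the support of $\Pi_\pm$, and $|\theta|\le|\xi|$ on that of $\Pi_0$. For dyadic $\lambda\ge1$, $P_\lambda$ is the sharp Fourier projection onto
\[
\{\lambda/2<\max(1,|\xi|,|\theta|)\le\lambda\}.
\]
This set has measure $O(\lambda^3)$, and on it $|\eta|\le\lambda^2$ and $|\omega|\le2\lambda^3$. Finally, $\mathcal H=D^{-1}\partial_x$ and $\Lambda=\mathcal HD^{1/2}$, so that $\partial_x=D^{1/2}\Lambda$.

For $\phi\in Y$ let $\varrho(y)=\int\phi^2dx$ and $\alpha(y)=\int\phi_x^2dx$. Then $\varrho'=-2\int\phi_x\Theta\phi\,dx$, so $\varrho\le2\|\phi_x\|_2\|\Theta\phi\|_2$. Also $\sup_x\phi^2\le(\varrho\alpha)^{1/2}$. H\"older's inequality in $y$ now gives \eqref{GN} and
\begin{equation}\label{emb}
\|\phi\|_q\lesssim\|\phi\|_Y\quad(2\le q\le6),\qquad \|f(\phi)\|_{L^{4/3}_yL^1_x}\lesssim\|\phi\|_Y^{k+1}.
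\end{equation}

We will use the known dispersive and Strichartz estimates \cite{Sa,BS}
\begin{equation}\label{disp}
\|U(t)\phi\|_\infty\lesssim|t|^{-1}\|\phi\|_1,\qquad\|U(t)\phi\|_{L^4_{txy}}\lesssim\|\phi\|_2 .
\end{equation}

\begin{lemma}[Smoothing]\label{smooth}
We have
\begin{gather}
\|D^{1/2}\Pi_0U(t)\phi\|_{L^8_xL^{8/3}_{ty}}+\|D^{1/2}\Pi_\pm U(t)\phi\|_{L^\infty_yL^2_{tx}}\lesssim\|\phi\|_2,\label{kato}\\
\|D\,\Pi_\pm\Gamma G\|_{L^\infty_yL^2_{tx}}\lesssim\|G\|_{L^1_yL^2_{tx}}.\label{ret}
\end{gather}
\end{lemma}

\begin{proof}
On the support of $\Pi_\pm$ we have $|\partial_\eta\omega|=2|\theta|\ge|\xi|$. The change of variable $\eta\mapsto\omega$ on each half-line and Plancherel's theorem bound the second term of \eqref{kato}. On the support of $\Pi_0$ we have $\partial_\xi\omega=3\xi^2-\theta^2\ge2\xi^2$. In the same way, $\|D\Pi_0U(t)\phi\|_{L^\infty_xL^2_{ty}}\lesssim\|\phi\|_2$. Analytic interpolation with the $L^4$ estimate bounds the first term.

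For \eqref{ret}, extend $G$ by zero and conjugate by $e^{-\epsilon t}$, $\epsilon>0$. The operator becomes the space-time multiplier $|\xi|\chi(\pm\theta/|\xi|)/(\epsilon+i(\tau-\omega))$. By Plancherel's theorem in $(t,x)$, it suffices to bound its inverse Fourier transform in $\eta$, uniformly in all the variables. After the substitution $\eta=\pm\xi|\xi|s$, this amounts to bounding
\[
\int\frac{g(s)e^{i\sigma s}}{s-\zeta}\,ds,\qquad g(s)=\frac{\chi(s)}{s+\zeta},
\]
for $\sigma\in\R$ and $\zeta=\zeta_1+i\zeta_2$ with $\zeta_1\ge0$, $\zeta_2\neq0$. The function $g$ is uniformly Lipschitz and $|g(s)|\lesssim(1+|s|)^{-1}$. The region $|s-\zeta_1|>1$ contributes $O(1)$ by Cauchy--Schwarz. In the remaining region we replace $g(s)$ by $g(\zeta_1)$, with error $O(1)$. Finally,
\[
\int_{-1}^1\frac{e^{i\sigma s}}{s-i\zeta_2}ds=i\int_{-1}^1\frac{s\sin\sigma s+\zeta_2\cos\sigma s}{s^2+\zeta_2^2}ds=O(1)
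\]
by the second mean value theorem.
\end{proof}

\begin{lemma}[Maximal function estimates]\label{max}
Let $2\le r<\infty$ and $\epsilon>0$. Let $t$ range over $\R$ if $r>2$, and over $[0,1]$ if $r=2$. Then
\[
\|P_\lambda U(t)\phi\|_{L^r_yL^\infty_{tx}}\lesssim\lambda^{\frac32-\frac2r+\epsilon}\|\phi\|_2,\qquad
\|P_\lambda U(t)\phi\|_{L^r_xL^\infty_{ty}}\lesssim\lambda^{\frac32-\frac1r+\epsilon}\|\phi\|_2 .
\]
\end{lemma}

\begin{proof}
The nonnegative symbol $\psi(\xi/\lambda)\psi(\theta/\lambda)$ equals $1$ on the support of $P_\lambda$. It is the sum, over all dyadic $0<N\le\lambda$, of $\varphi(\xi/N)\psi(\theta/\lambda)$. Let $K_N(t,x,y)$ be the kernel of $U(t)$ composed with the latter multiplier. By $TT^*$ and Young's inequality, the squares of the two operator norms are controlled by
\[
\sum_N\|K_N\|_{L^{r/2}_yL^\infty_{tx}}\qquad\text{and}\qquad\sum_N\|K_N\|_{L^{r/2}_xL^\infty_{ty}},
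\]
where $|t|\le1$ if $r=2$.

In the variables $\xi=N\xi'$, $\eta=N\lambda\eta'$, the symbol is a fixed bump function supported away from $\xi'=0$. Its kernel is bounded in $L^1$, so \eqref{disp} gives $|K_N|\lesssim\min(N^2\lambda,|t|^{-1})$. In these variables all derivatives of $t\omega$ are $O(N\lambda^2|t|)$. Integrating by parts,
\begin{equation}\label{tail}
\begin{aligned}
|K_N|&\lesssim N^2\lambda\,(1+N\lambda|y|)^{-2}&&\text{if }|y|\ge C\lambda|t|,\\
|K_N|&\lesssim N^2\lambda\,(1+N|x|)^{-2}&&\text{if }|x|\ge C\lambda^2|t|.
\end{aligned}
\end{equation}
Combining these bounds,
\[
\sup_{t,x}|K_N|\lesssim\frac{N^2\lambda}{1+N^2|y|},\qquad\sup_{t,y}|K_N|\lesssim\frac{N^2\lambda}{1+N^2|x|/\lambda}.
\]
For $q>1$, the $L^q$ norms of these functions are $O(N^{2-2/q}\lambda)$ and $O(N^{2-2/q}\lambda^{1+1/q})$. Their sums over $N$ are $O(\lambda^{3-2/q})$ and $O(\lambda^{3-1/q})$. The choice $q=r/2$ settles the case $r>2$.

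If $r=2$, we use H\"older's inequality with $q$ close to $1$ on $|y|\le C\lambda$, respectively $|x|\le C\lambda^2$. By \eqref{tail}, the complements contribute $O(\sum N)=O(\lambda)$ and $O(\sum N\lambda)=O(\lambda^2)$.
\end{proof}

To pass from free solutions to $X_T$, we use variation norms. For a continuous $L^2$-valued function $\phi(t)$ set
\[
\Var_a(\phi)=\sup_t\|\phi(t)\|_2+\sup_{t_0<\dots<t_n}\Big(\sum_j\|\phi(t_{j+1})-\phi(t_j)\|_2^a\Big)^{1/a}.
\]
If $1\le a<b<\infty$, then $\phi=\sum_nc_n\phi_n$, where $\sum|c_n|\lesssim\Var_a(\phi)$ and each $\phi_n$ is a step function whose values have $\ell^b(L^2)$ norm at most $1$. This is the embedding $V^a\subset U^b$ of \cite[Section 2]{HHK}.

Let $Z$ be one of our mixed norms and let the time intervals $I_j$ be disjoint. Minkowski's inequality shows that $\|\sum\one_{I_j}g_j\|_Z^b\le\sum\|g_j\|_Z^b$ if both exponents of $Z$ are at least $b$, and that $\sum\|\one_{I_j}g\|_Z^a\le\|g\|_Z^a$ if both are at most $a$. The first inequality gives the following \emph{transfer principle}. An estimate for $U(t)\phi$ in a norm with both exponents larger than $a$ remains true for $U(t)\phi(t)$, with $\|\phi\|_2$ replaced by $C\Var_a(\phi)$.

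\begin{proposition}\label{PX}
Every $z\in X_T$ is continuous in time with values in $L^2$, and
\begin{equation}\label{X}
\Var_2(U(-t)z)+\|z\|_{L^4_{txy}}+\|\Lambda\Pi_0z\|_{L^8_xL^{8/3}_{ty}}+\|\Lambda\Pi_\pm z\|_{L^\infty_yL^2_{tx}}\lesssim\|z\|_{X_T}.
\end{equation}
Let $u\in X^1_T$, and assume $T\le1$ if $k=2$. Then
\begin{equation}\label{S}
\|P_\lambda u\|_{S_T}\lesssim\lambda^{-\delta}\|u\|_{X_T^1},\qquad\|u\|_{S_T}+\|u\|_{L^q_{txy}}\lesssim\|u\|_{X^1_T}\quad(4\le q<12).
\end{equation}
Moreover, for $T\le1$,
\begin{equation}\label{short}
\|u-u(0)\|_{L^k_yL^\infty_{tx}}+\|u\|_{L^{4k/3}_xL^{4k}_{ty}}+\|u\|_{L^{4(k-1)}_{txy}}\lesssim T^\delta\|u\|_{X^1_T}.
\end{equation}
\end{proposition}

\begin{proof}
Write $z=U(t)\phi+\Gamma(H+D^{1/2}G)$. The duals of the $L^4$ estimate and of \eqref{kato} give, for every interval $I$,
\[
\Big\|\int_IU(-s)(H+D^{1/2}G)\,ds\Big\|_2\lesssim\|\one_IH\|_{L^{4/3}_{txy}}+\|\one_IG\|_{L^1_yL^2_{tx}}+\|\one_IG\|_{L^{8/7}_xL^{8/5}_{ty}}.
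\]
This defines $\Gamma$ on $\N_T$ and proves continuity. It also gives the bound for $\Var_2$, together with $\Var_{4/3}(U(-t)\Gamma H)\lesssim\|H\|_{L^{4/3}}$. The transfer principle and the unitarity of $\mathcal H$ bound the second and third terms of \eqref{X}, and the contribution of $H$ to the fourth. The contribution of $G$ to the fourth term is \eqref{ret}.

Now let $\|u\|_{X_T^1}=1$. Then $\Var_2(U(-t)P_\lambda u)\lesssim\lambda^{-1}$. Hence $P_\lambda u$ is $O(\lambda^{-1})$ in $L^4_{txy}$ and $O(\lambda^{1/2})$ in $L^\infty_{txy}$, so it is $O(\lambda^{1/2-6/q})$ in $L^q_{txy}$. Note that $4\le4(k-1)<12$. For $r>2$, Lemma \ref{max} and the transfer principle give
\begin{equation}\label{maxu}
\|P_\lambda u\|_{L^r_yL^\infty_{tx}}\lesssim\lambda^{\frac12-\frac2r+\epsilon},\qquad\|P_\lambda u\|_{L^r_xL^\infty_{ty}}\lesssim\lambda^{\frac12-\frac1r+\epsilon}.
\end{equation}
If $T\le1$, Bernstein's inequality gives $\|P_\lambda F\|_{L^{4/3}_tL^2_{xy}}\lesssim\lambda^C\|F\|_{\N_T}$. Therefore
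\begin{equation}\label{dt}
\Var_1(U(-t)P_\lambda u)\lesssim\lambda^C,\qquad\|\partial_tP_\lambda u\|_{L^1_tL^2_{xy}}\lesssim T^{1/4}\lambda^C .
\end{equation}
By H\"older's inequality, $\Var_a(U(-t)P_\lambda u)\lesssim\lambda^{-1+\epsilon}$ for some $a=a(\epsilon)<2$. So \eqref{maxu} also holds for $r=2$ when $T\le1$. Next,
\begin{equation}\label{interp}
\|g\|_{L^{4k/3}_xL^{4k}_{ty}}\le\|g\|_{L^4_{txy}}^{1/k}\,\|g\|_{L^{2(k-1)}_xL^\infty_{ty}}^{1-1/k}.
\end{equation}
Thus the first two norms in $\|P_\lambda u\|_{S_T}$ are $O(\lambda^{1/2-2/k+\epsilon})$. Since $k<4$, \eqref{S} follows.

For \eqref{short}, each of the three norms of the piece at frequency $\lambda$ is $O(\lambda^{-\delta})$ by \eqref{S}. It is also $O(T^\delta\lambda^C)$. For the first norm this follows from \eqref{dt} and the Minkowski and Bernstein inequalities. For the other two it follows from \eqref{interp}, \eqref{maxu}, Bernstein's inequality and H\"older's inequality in time. Take the smaller bound and sum over $\lambda$.
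\end{proof}

In particular $X_T$ and $X^1_T$ are Banach spaces, and they are stable under restriction and gluing of time intervals. Apply \eqref{S} to $U(t)\phi$ at $t=0$, and split frequencies as in the last step. We find, for $h\in\R^2$,
\begin{equation}\label{static}
\|\phi\|_{L^k_yL^\infty_x}\lesssim\|\phi\|_Y,\qquad\|\phi-\phi(\cdot-h)\|_{L^k_yL^\infty_x}\lesssim|h|^\delta\|\phi\|_Y .
\end{equation}

We also need a commutator estimate on the line.

\begin{lemma}\label{comm}
$\|[D^{1/2},V]D^{1/2}g\|_{L^{4/3}(\R)}\lesssim\|V'\|_{L^2(\R)}\|g\|_{L^4(\R)}$.
\end{lemma}

\begin{proof}
Use the Littlewood--Paley pieces defined by $\varphi$ and $\psi$. The part $\sum_N[D^{1/2},V_{\le N/8}]D^{1/2}g_N$ is a Coifman--Meyer multiplier applied to $(V',g)$, because $(\sqrt{1+s}-1)/s$ is smooth for $|s|\le1/2$. Such multipliers map $L^2\times L^4$ to $L^{4/3}$ \cite{CM}. The rest, paired with $h\in L^4$, equals
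\[
\sum_N\int V_N\big(D^{1/2}g_{\le4N}\,D^{1/2}h_{\le16N}-h\,Dg_{\le4N}\big)dx .
\]
We have $\|(NV_N)_N\|_{L^2\ell^2}\lesssim\|V'\|_{L^2}$. For $a>0$, the Littlewood--Paley inequality and a geometric series give $\|(N^{-a}D^ag_{\le CN})_N\|_{L^4\ell^2}\lesssim\|g\|_{L^4}$, and likewise for $h$. Cauchy--Schwarz in $N$ and H\"older in $x$ finish the proof.
\end{proof}

For coefficients $V(t,x,y)$ we use the norms
\[
[V]=\|V\|_{L^1_yL^\infty_{tx}}+\|V\|_{L^{4/3}_xL^4_{ty}},\qquad\|V\|_{\V_T}=[V]+\|V_x\|_{L^2_{txy}}.
\]
The product $Vz_x$ means $\partial_x(Vz)-V_xz$.

\begin{proposition}\label{prod}
For $z\in X_T$,
\begin{gather}
\|Vz_x\|_{\N_T}+\|\partial_x(Vz)\|_{\N_T}\lesssim\|V_x\|_{L^2_{txy}}\|z\|_{X_T}+[V]^{1/2}\big\||V|^{1/2}\Lambda z\big\|_{L^2_{txy}},\label{p1}\\
\big\||V|^{1/2}\Lambda z\big\|_{L^2_{txy}}\lesssim[V]^{1/2}\|z\|_{X_T}.\label{p2}
\end{gather}
In particular, the left side of \eqref{p1} is $O(\|V\|_{\V_T}\|z\|_{X_T})$.
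\end{proposition}

\begin{proof}
The function $|V|^{1/2}$ has norm at most $[V]^{1/2}$ in both $L^2_yL^\infty_{tx}$ and $L^{8/3}_xL^8_{ty}$. Using the first norm for $\Pi_\pm z$ and the second for $\Pi_0z$, we get \eqref{p2} from \eqref{X}. Next,
\begin{equation}\label{split}
Vz_x=D^{1/2}(V\Lambda z)-[D^{1/2},V]D^{1/2}\mathcal Hz,
\end{equation}
as one sees by mollifying $z$ in $x$. The commutator and $V_xz$ lie in $L^{4/3}_{txy}$, by Lemma \ref{comm} and H\"older's inequality. Finally $|V\Lambda z|=|V|^{1/2}\cdot|V|^{1/2}|\Lambda z|$, and H\"older's inequality puts this in $L^1_yL^2_{tx}\cap L^{8/7}_xL^{8/5}_{ty}$.
\end{proof}

\section{Well-posedness theory for $2\le k<4$}\label{S3}

We begin with the nonlinear estimates. Since $k\ge2$, we have $|f'(u)|\lesssim|u|^k$, $|f''(u)|\lesssim|u|^{k-1}$ and $|f''(u)-f''(v)|\lesssim(|u|+|v|)^{k-2}|u-v|$. H\"older's inequality and Proposition \ref{PX} give, with $T\le1$ if $k=2$,
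\begin{align}
\|f'(u)\|_{\V_T}&\lesssim\|u\|_{S_T}^{k-1}\|u\|_{X^1_T},\label{n1}\\
\|f'(u)-f'(v)\|_{\V_T}&\lesssim(\|u\|_{S_T}+\|v\|_{S_T})^{k-2}(\|u\|_{X_T^1}+\|v\|_{X_T^1})\|u-v\|_{S_T}\notag\\
&\quad+\|u\|_{L^{4(k-1)}_{txy}}^{k-1}\|u-v\|_{X^1_T}.\label{n2}
\end{align}
We also have $\|\Gamma\partial_xg\|_{X_T^1}\le\|g_x\|_{\N_T}+\|g_{xx}\|_{\N_T}+\|g_y\|_{\N_T}$. For $g=f(u)$, the chain rule, justified by mollification and \eqref{S}, reads
\begin{equation}\label{chain}
g_x=f'(u)u_x,\qquad g_{xx}=\partial_x(f'(u)u_x),\qquad g_y=f'(u)\,\partial_x\Theta u .
\end{equation}
These are the products of Proposition \ref{prod}, with $z=u,\ u_x,\ \Theta u$.

\subsection{The linear equation with a large coefficient}

Fix a real even Schwartz function $\beta$ with $\int\beta^2=1$ and $\widehat\beta$ supported in $[-1,1]$. For $K\ge1$ let $b(y)=K^{1/2}\beta(Ky)$. Let $W(x,y)$ be real, with
\begin{equation}\label{W}
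\|W\|_1+\|W\|_{L^1_yL^\infty_x}\le A,\qquad A\ge1 .
\end{equation}
Define
\[
W_K=W*\big(b(x)^2b(y)^2\big),\qquad\A z=\Gamma\partial_x(W_Kz).
\]
In this section $C_*$ denotes constants that depend on $A$ and $K$. Constants implied by $\lesssim$ do not depend on them.

The function $\widehat{W_K}$ is bounded by $A$ and supported in $[-2K,2K]^2$. Each derivative of $W_K$ is bounded by $C_*$ in every mixed Lebesgue space on $\R^2$. So for $T\le1$,
\begin{equation}\label{WK}
\|W_K\|_{L^1_yL^\infty_{tx}}\le A,\qquad\|W_K\|_{L^{4/3}_xL^4_{ty}}+\|\partial_xW_K\|_{L^2_{txy}}\le C_*T^{1/4}.
\end{equation}
Also $|W_K(x,y)|\le\int\|W(\cdot,y_0)\|_{L^\infty_x}b(y-y_0)^2dy_0$, whence
\begin{equation}\label{dom}
\big\||W_K|^{1/2}g\big\|_{L^2_{txy}}\le A^{1/2}\sup_{y_0}\|b(y-y_0)g\|_{L^2_{txy}}.
\end{equation}

\begin{proposition}\label{large}
There is $T_0=T_0(A,K)\in(0,1]$ such that, for $T\le T_0$, the operator $I-\A$ is invertible on $X^1_T$. Its inverse has norm at most $C_0A^2$, where $C_0$ is an absolute constant.
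\end{proposition}

\begin{proof}
We first show that, for small $T$,
\begin{equation}\label{apriori}
\|z\|_{X_T}\lesssim A^2\|z-\A z\|_{X_T}\qquad(z\in X_T).
\end{equation}
Write $z^2=\A z$, $z^1=z-z^2$ and $n=\|z^1\|_{X_T}+\|z^2\|_{X_T}$.

\textbf{Step 1: a positive commutator.} For $0<\epsilon<1$, let $\Pi$ be the multiplier with symbol
\[
\pi(\xi,\eta)=\one_{|\xi|\ge1}\,\chi(\theta/|\xi|)\,\psi(\epsilon\xi)\psi(\epsilon\eta).
\]
Put $w=\Pi z^2$ and $w^1=\Pi z^1$. These functions are real, and their spectra are compact and avoid $\xi=0$. The symbol $\xi\pi$ is $O(K)$ for $|\xi|\le10K$, and its gradient is bounded for $|\xi|>1$, uniformly in $\epsilon$. So it changes by at most $C_*$ under translations from $[-2K,2K]^2$. Young's inequality in the Fourier variables gives $\|[\partial_x\Pi,W_K]\|_{L^2\to L^2}\le C_*$. Thus $w(0)=0$ and
\[
w_t+w_{xxx}-\partial_y\Theta w=W_K\partial_x(w+w^1)+r,\qquad\|r(t)\|_2\le C_*n .
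\]
Fix $y_0$, write $b$ for $b(y-y_0)$, and let $a(y)=\int_{-\infty}^yb^2$. Then $0\le a\le1$. Since $w_y=\partial_x\Theta w$,
\[
\frac{d}{dt}\int aw^2+2\int b^2w\,\Theta w=-\int a\,(\partial_xW_K)w^2+2\int aw\,W_Kw^1_x+2\int awr .
\]
As $\int w\,\partial_x^{-1}w\,dx=0$, we have $\int b^2w\,\Theta w=\int bw\,\Theta(bw)$. On the spectrum of $bw$ we have $\theta\ge|\xi|/2-K$. Therefore
\[
2\int b^2w\,\Theta w\ge\|bD^{1/2}w\|_2^2-C_*n^2 .
\]
For the term with $w^1$ we use \eqref{split}. The operator $[D^{1/2},W_K]D^{1/2}$ has norm at most $C_*$ on $L^2$, because $\big||\xi+\xi'|^{1/2}-|\xi|^{1/2}\big|\,|\xi|^{1/2}\le|\xi'|$. Hence
\[
\Big|\int aw\,W_Kw^1_x\Big|\le\big\||W_K|^{1/2}D^{1/2}w\big\|_2\,\big\||W_K|^{1/2}\Lambda w^1\big\|_2+C_*n^2 .
\]
Let $\mathcal K=\sup_{y_0}\|b(y-y_0)D^{1/2}w\|_{L^2_{txy}}$, which is finite. By \eqref{X} we have $\|\Lambda w^1\|_{L^\infty_yL^2_{tx}}\lesssim\|z^1\|_{X_T}$, uniformly in $\epsilon$. Integrate in time, drop the term $\int aw(T)^2\ge0$, and use \eqref{dom}. This gives
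\[
\mathcal K^2\lesssim A\,\mathcal K\,\|z^1\|_{X_T}+C_*Tn^2,\qquad\text{so}\qquad\mathcal K\lesssim A\|z^1\|_{X_T}+C_*T^{1/2}n .
\]
Since $b$ does not depend on $x$, we may replace $D^{1/2}$ by $\Lambda$ in $\mathcal K$. The same argument works for $\chi(-\theta/|\xi|)$, with the weight $1-a$. Letting $\epsilon\to0$ and using \eqref{dom},
\begin{equation}\label{pc}
\big\||W_K|^{1/2}\Lambda\one_{|\xi|\ge1}\Pi_\pm z^2\big\|_{L^2_{txy}}\lesssim A^{3/2}\|z^1\|_{X_T}+C_*T^{1/2}n .
\end{equation}

\textbf{Step 2: the estimate in $X_T$.} In the same weighted norm, $\one_{|\xi|<1}\Pi_\pm z^2$ contributes at most $C_*T^{1/2}n$. By \eqref{X} and the second bound in \eqref{WK}, $\Pi_0z^2$ contributes at most $C_*T^{1/8}n$. For $z^1$ we use \eqref{p2}. Inserting these bounds and \eqref{pc} in \eqref{p1},
\[
\|z^2\|_{X_T}\le\|\partial_x(W_Kz)\|_{\N_T}\lesssim A^2\|z^1\|_{X_T}+C_*T^{1/8}n .
\]
For small $T$ this proves \eqref{apriori}.

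\textbf{Step 3: conclusion.} For $u\in X_T^1$,
\[
\partial_x\A u=\A u_x+\Gamma\partial_x\big((\partial_xW_K)u\big),\qquad
\Theta\A u=\A\Theta u+\Gamma\big((\partial_yW_K)u-(\partial_xW_K)\Theta u\big).
\]
The extra forcing terms have $L^{4/3}_{txy}$ norm at most $C_*T^{1/2}\|u\|_{X^1_T}$. Hence $\A$ is bounded on $X^1_T$, and \eqref{apriori} holds in $X_T^1$ after decreasing $T_0$. The same estimate holds for $\sigma\A$, $0\le\sigma\le1$, because $\sigma W$ satisfies \eqref{W}. The method of continuity gives invertibility.
\end{proof}

\subsection{Local well-posedness in $Y$}

\begin{proof}[Proof of Theorem \ref{T1}: existence, uniqueness and dependence]
Assume $B\ge1$ and take $W=f'(u_0)$. By \eqref{emb} and \eqref{static}, condition \eqref{W} holds with $A=CB^k$, and
\begin{equation}\label{WWK}
\|W-W_K\|_{L^1_yL^\infty_x}\lesssim B^kK^{-\delta}.
\end{equation}
For $T\le T_0(A,K)$, the integral equation is equivalent to
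\[
u=\Phi(u):=(I-\A)^{-1}\big[U(t)u_0+N(u)\big],\qquad N(u)=\Gamma\partial_x\big(f(u)-W_Ku\big).
\]
We apply \eqref{chain} and Proposition \ref{prod}. The terms in which a derivative falls on $W_K$ are placed in $L^{4/3}_{txy}$. We obtain
\begin{equation}\label{Ndiff}
\begin{aligned}
\|N(u)-N(v)\|_{X^1_T}&\lesssim\big(\|f'(u)-W_K\|_{\V_T}+C_*T^{1/2}\big)\|u-v\|_{X^1_T}\\
&\quad+\|f'(u)-f'(v)\|_{\V_T}\|v\|_{X^1_T}.
\end{aligned}
\end{equation}
The case $v=0$ bounds $N(u)$ itself.

Fix any $R\ge2C_0A^2B$ with $R\ge B$, and let
\[
E_T=\{u\in X_T^1:\ u(0)=u_0,\ \|u\|_{X^1_T}\le R\}.
\]
For $u,v\in E_T$, estimates \eqref{short}, \eqref{WK} and \eqref{WWK} give
\[
\|f'(u)-W_K\|_{\V_T}\lesssim B^kK^{-\delta}+R^kT^\delta+C_*T^{1/4}.
\]
Since $u-v$ vanishes at $t=0$, \eqref{short} gives $\|u-v\|_{S_T}\lesssim T^\delta\|u-v\|_{X_T^1}$. By \eqref{n2},
\[
\|f'(u)-f'(v)\|_{\V_T}\lesssim R^{k-1}T^\delta\|u-v\|_{X^1_T}.
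\]
The bound $C_0A^2$ of Proposition \ref{large} does not depend on $K$. So we may first choose $K=K(B)$ large and then $T=T(B,R)$ small, in such a way that $\Phi$ maps $E_T$ into itself with Lipschitz constant $1/2$. This gives existence. Since $R$ may be arbitrarily large, any two solutions in $X_T^1$ agree on a short interval, and then on $[0,T]$ by iteration.

Let $v$ be the solution with datum $v_0$, where $\|v_0\|_Y\le B$. Keep the coefficient $W_K$ built from $u_0$, and apply \eqref{Ndiff}. Now \eqref{short} and \eqref{static} give $\|u-v\|_{S_T}\lesssim\|u_0-v_0\|_Y+T^\delta\|u-v\|_{X_T^1}$. The same choices yield $\|u-v\|_{X^1_T}\le C(B)\|u_0-v_0\|_Y$.
\end{proof}

\subsection{Conservation laws and global theory}

\begin{proof}[Proof of Theorem \ref{T1}: conservation laws]
We work directly with the integral equation, as in \cite{Oz}. If $z=U(t)\phi+\Gamma F$ with $F\in L^{4/3}_{txy}$, then by density and \eqref{X},
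\begin{equation}\label{L2id}
\|z(t)\|_2^2-\|\phi\|_2^2=2\int_0^t\!\!\int zF .
\end{equation}
Let $V=f'(u)$. By \eqref{S}, $V$ and $V_x$ lie in $L^2_{txy}$. So $\partial_xf(u)=Vu_x\in L^{4/3}_{txy}$, and \eqref{L2id} gives the conservation of mass.

The functions $z=u_x$ and $z=\Theta u$ have forcing terms $Vz_x+V_xz$ and $Vz_x$, respectively. Let $J_\epsilon$ be a mollifier in $x$. Since $V_x\in L^2$ and $z\in L^4$, Friedrichs' commutator lemma \cite[Lemma II.1]{DL} gives $J_\epsilon(Vz_x)-V\partial_xJ_\epsilon z\to0$ in $L^{4/3}_{txy}$. Apply \eqref{L2id} to $J_\epsilon z$ and pass to the limit:
\begin{equation}\label{kin}
\Big[\tfrac12\|u_x\|_2^2+\tfrac12\|\Theta u\|_2^2\Big]_0^t=\frac12\int_0^t\!\!\int V_x\big(u_x^2-(\Theta u)^2\big).
\end{equation}
Now let $J_\epsilon$ mollify in both variables and put $u^\epsilon=J_\epsilon u$. Integration by parts gives
\[
\frac{d}{dt}\,\frac{\mu}{k+2}\int|u^\epsilon|^{k+2}=-\frac12\int\partial_x\big(f'(u^\epsilon)\big)\big((u_x^\epsilon)^2-(\Theta u^\epsilon)^2\big)+\int f(u^\epsilon)J_\epsilon\partial_xf(u).
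\]
After integration in time, the first term on the right tends to minus the right side of \eqref{kin}. The second tends to $\iint f(u)\partial_xf(u)=0$, because $u_x\in L^4_{txy}$ and $u\in L^q_{txy}$ for $q=\frac43(2k+1)\in(4,12)$. So the energy is conserved.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{T2} and Corollary \ref{C1}]
If $\mu=1$, mass and energy bound $\|u(t)\|_Y$. If $\mu=-1$, then \eqref{GN} gives $p(\mathcal G(u(t)))\le E(u_0)<p(g_0)$, so $\mathcal G(u(t))<g_0$ by continuity. In both cases Theorem \ref{T1} can be iterated with a fixed time step.
\end{proof}

\section{Scattering theory for $2<k<4$}\label{S4}

\subsection{The scattering criterion}

\begin{proof}[Proof of Proposition \ref{P1}]
For $k>2$, estimates \eqref{S}, \eqref{n1} and \eqref{n2} hold with $T=\infty$. Consider
\[
E_\infty=\{u\in X^1_\infty:\ \|u\|_{X^1_\infty}\le2B,\ \|u\|_{S_\infty}\le2\varepsilon\}.
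\]
By \eqref{chain} and Proposition \ref{prod}, for $u,v\in E_\infty$,
\begin{align*}
\|\Gamma\partial_xf(u)\|_{X^1_\infty}&\lesssim\varepsilon^{k-1}B^2,\\
\|\Gamma\partial_x(f(u)-f(v))\|_{X^1_\infty}&\lesssim(\varepsilon^{k-1}B+\varepsilon^{k-2}B^2)\|u-v\|_{X^1_\infty}.
\end{align*}
Since $k>2$, the map $u\mapsto U(t)u_0+\Gamma\partial_xf(u)$ is a contraction of $E_\infty$ when $\varepsilon$ is small. By uniqueness, its fixed point is the solution of Theorem \ref{T1}. By \eqref{X}, $U(-t)u(t)$ has finite $2$-variation in $Y$, so it converges as $t\to\infty$. Small data are covered by \eqref{S}.
\end{proof}

\subsection{An interaction Morawetz estimate}

In the rest of the paper $\mu=1$, $u$ is the global solution of Theorem \ref{T2}, and constants may depend on $\|u_0\|_Y$.

\begin{proposition}\label{decay}
Let $2\le k<4$. Then, for $T\ge4$,
\[
\frac1T\int_0^T\|u(t)\|_3\,dt\lesssim T^{-\delta}.
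\]
\end{proposition}

\begin{proof}
Set $R=T^{1/2}$ and $\nu=R^{-7/8}$. Write $u=\ell+w$, where $\ell$ is the sharp Fourier projection of $u$ onto $|\xi|\le\nu$, and let $v=\Theta w$. Define the following functions of $(t,y)$:
\[
\rho=\int w^2dx,\quad m=\int wv\,dx,\quad\tau=\int v^2dx,\quad\sigma=\int(\partial_x^{-1}w)^2dx,\quad\gamma=\int|u|^{k+2}dx .
\]
They are bounded in $L^1_y$ uniformly in time, except for $\sigma$, which satisfies $\|\sigma\|_{L^1_y}\lesssim\nu^{-2}$.

\textbf{Step 1: local conservation laws.} The function $w$ solves $w_t=-w_{xxx}+v_y+g$, where $g$ is the projection of $\partial_xf(u)$ onto $|\xi|>\nu$. We use $w_y=v_x$ and, for $q=\partial_x^{-1}w$, the identity $qq_{yyy}=\partial_y\big(\frac12(q^2)_{yy}-\frac32q_y^2\big)$. This gives
\begin{align*}
\rho_t&=2m_y+2\int w\,\partial_xf(u)\,dx,\\
m_t&=\partial_y\Big(2\tau+\int wf(u)\,dx\Big)-\tfrac12\sigma_{y}{}_{yy}+2\int v\,\partial_xf(u)\,dx .
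\end{align*}
These identities hold in the sense of distributions. They are justified by mollification, since $u,\Theta u\in L^4$ and $f(u),\partial_xf(u)\in L^{4/3}$ on bounded time intervals. In the same way,
\[
\int u\,\partial_xf(u)\,dx=0,\qquad\int\Theta u\,\partial_xf(u)\,dx=-\frac{\gamma_y}{k+2}.
\]
Therefore
\begin{equation}\label{laws}
\rho_t=2m_y+e_0,\qquad m_t=\partial_y\Big(2\tau+\frac{k}{k+2}\gamma-e_2\Big)-\frac12\sigma_{yyy}+e_1,
\end{equation}
where
\[
e_0=2\int f(u)\,\ell_x\,dx,\qquad e_1=2\int f(u)\,\partial_x\Theta\ell\,dx,\qquad e_2=\int f(u)\,\ell\,dx .
\]
By Theorem \ref{T1} and \eqref{X}, $u$ and $\Theta u$ are uniformly bounded in $L^4_{txy}$ on unit time intervals. On such an interval, Bernstein's inequality in $x$ gives
\[
\|\ell\|_{L^4_{ty}L^\infty_x}\lesssim\nu^{1/4},\qquad\|\ell_x\|_{L^4_{ty}L^\infty_x}+\|\partial_x\Theta\ell\|_{L^4_{ty}L^\infty_x}\lesssim\nu^{5/4}.
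\]
Together with \eqref{emb}, this yields
\begin{equation}\label{err}
\int_0^T\!\!\int\big(|e_0|+|e_1|\big)\,dy\,dt\lesssim T\nu^{5/4},\qquad\int_0^T\!\!\int|e_2|\,dy\,dt\lesssim T\nu^{1/4}.
\end{equation}

\textbf{Step 2: the interaction functional.} Let $a(0)=0$ and $a'(y)=\int\psi(s+y/R)\psi(s)\,ds$. Then $|a|\lesssim R$, $0\le a'\lesssim1$, $|a'''|\lesssim R^{-2}$, and $a'(y)\ge1$ for $|y|\le R$. The functional
\[
I(t)=\iint a(y-y')\,m(t,y)\,\rho(t,y')\,dy\,dy'
\]
is $O(R)$. By \eqref{laws}, with $a$ and its derivatives evaluated at $y-y'$,
\begin{align*}
-I'&=2\iint a'\big(\tau(y)\rho(y')-m(y)m(y')\big)+\iint a'\Big(\frac k{k+2}\gamma-e_2\Big)(y)\,\rho(y')\\
&\quad-\frac12\iint a'''\sigma(y)\rho(y')-\iint a\big(e_1(y)\rho(y')+m(y)e_0(y')\big).
\end{align*}
Write $\psi_s(y)=\psi((y-s)/R)$, so that $a'(y-y')=R^{-1}\int\psi_s(y)\psi_s(y')\,ds$. By Cauchy--Schwarz, $(\int\psi_sm)^2\le\int\psi_s\tau\int\psi_s\rho$. Hence the first term is nonnegative. Define
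\[
\mathcal D(t)=\sup_{y_0}\Big(\int_{|y-y_0|\le1}\gamma\,dy\Big)\Big(\int_{|y-y_0|\le1}\rho\,dy\Big)\le\iint a'\,\gamma(y)\rho(y').
\]
Integrating in time and using \eqref{err},
\begin{equation}\label{mor}
\frac1T\int_0^T\mathcal D\,dt\lesssim\frac RT+\nu^{1/4}+(R\nu)^{-2}+R\nu^{5/4}\lesssim T^{-3/64}.
\end{equation}

\textbf{Step 3: decay in $L^3$.} Let $h=T^{-1/128}$. A bar denotes convolution on $\R^2$ with a standard mollifier supported in the ball of radius $h$. Jensen's inequality gives $|\bar u|^{k+2}|\bar w|^2\lesssim h^{-4}\mathcal D$ at every point. Bernstein's inequality gives $|\bar u-\bar w|=|\bar\ell|\lesssim(\nu/h)^{1/2}$. Thus
\[
\|\bar u\|_\infty\lesssim(h^{-4}\mathcal D)^{\frac1{k+4}}+(\nu/h)^{1/2}.
\]
Since $|\eta|^{1/2}\le|\xi|+|\theta|$, we have $Y\subset H^{1/2}$, so $\|u-\bar u\|_2\lesssim h^{1/2}$. Interpolating with $L^6$ for $u-\bar u$, and with $L^2$ for $\bar u$, we get
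\[
\|u\|_3\lesssim h^{1/4}+\|\bar u\|_\infty^{1/3}.
\]
By \eqref{mor}, the time average of $h^{-4}\mathcal D$ is $O(T^{-1/64})$. Also $\nu/h\le T^{-1/4}$. H\"older's inequality in time completes the proof.
\end{proof}

\subsection{Scattering for large data}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $B=\sup_t\|u(t)\|_Y$, and let $\varepsilon$ be given by Proposition \ref{P1}. It is enough to find a time $T$ with $\|U(t)u(T)\|_{S_\infty}\le\varepsilon$.

Let $Q$ be the multiplier with symbol $\psi(\xi/\lambda)\psi(\eta/\lambda^2)$. It is the identity on the region $\max(|\xi|,|\theta|)\le\lambda$. By \eqref{S}, we can fix $\lambda$ so large that
\[
\|(1-Q)U(t)u(T)\|_{S_\infty}\le\varepsilon/2\qquad\text{for all }T.
\]
Choose $k'\in(2,k)$. Estimate \eqref{S}, with $k'$ in place of $k$, bounds $QU(t)u(T)$ in the corresponding auxiliary space, uniformly in $T$. Each of the three norms in $S_\infty$ interpolates between its counterpart for $k'$ and $L^\infty_{txy}$. So it suffices to show that
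\begin{equation}\label{goal}
\liminf_{T\to\infty}\ \sup_{t\ge0}\|QU(t)u(T)\|_\infty=0 .
\end{equation}
By Duhamel's formula,
\[
QU(t)u(T)=QU(t+T)u_0+\int_0^TU(t+T-s)\,Q\partial_xf(u(s))\,ds .
\]
The first term tends to $0$ in $L^\infty$ as $T\to\infty$, uniformly in $t\ge0$. This follows from \eqref{disp}, Bernstein's inequality and the density of $L^1\cap L^2$ in $L^2$. For the second term we use
\[
\|U(t)Q\partial_x\|_{L^1\to L^\infty}\le\frac{C_\lambda}{1+|t|},\qquad\|f(u)\|_1\le\|u\|_3^{5-k}\|u\|_6^{2k-4}\lesssim\|u\|_3 .
\]
Its $L^\infty$ norm is therefore at most a constant times
\[
J(T)=\int_0^T\frac{\|u(s)\|_3}{1+T-s}\,ds .
\]
By Proposition \ref{decay},
\[
\frac1{T_1}\int_{T_1}^{2T_1}J(T)\,dT\le\frac{\log(1+2T_1)}{T_1}\int_0^{2T_1}\|u(s)\|_3\,ds\lesssim T_1^{-\delta}\log(1+2T_1),
\]
which tends to $0$ as $T_1\to\infty$. This proves \eqref{goal}, and the theorem follows.
\end{proof}

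\end{document}
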